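\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Zb}{\overline{\Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\half}{\tfrac12}
\newcommand{\sumh}{\mathop{\sideset{}{^\mathrm{h}}\sum}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}

\begin{document}

\title[Non-vanishing of all even central values]
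{Non-vanishing of all even central values at large prime power level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p$. Mollified moments show that at least a quarter of the primitive forms of weight $k$ and level $p^\nu$, counted harmonically, have a non-zero central $L$-value as $\nu\to\infty$. We prove that, for every even $k$ outside a finite set depending on $p$ and for $\nu$ large, \emph{every} such form of root number $+1$ has a non-zero central value. For all $k$, the number of exceptions is $O_p(kp^{\nu/2})$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper asks which primitive forms of weight $k$ and level $q=p^\nu$ have a vanishing central value, when the prime $p$ is fixed and $\nu$ is large.

Let us fix the vocabulary. For even $k\ge2$, let $\mathrm H_k^*(q)$ be the set of primitive forms of weight $k$ on $\Gamma_0(q)$. For $f=\sum a_f(n)e(nz)$ in this set, put
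\[
\lambda_f(n)=a_f(n)n^{-(k-1)/2},\qquad L(s,f)=\sum_{n\ge1}\lambda_f(n)n^{-s}.
\]
The functional equation relates $s$ to $1-s$ with a sign $\varepsilon_f=\pm1$, and $L(\half,f)=0$ when $\varepsilon_f=-1$. A superscript $\mathrm h$ on a sum means that $f$ is weighted by $\Gamma(k-1)/((4\pi)^{k-1}\langle f,f\rangle)$. We call $f$ \emph{exceptional} if its level is $p^\nu$ with $\nu\ge2$, if $\varepsilon_f=1$, and if $L(\half,f)=0$.

Rouymi \cite{R1} proved that
\begin{equation}\label{mass}
\sumh_{\substack{f\in \mathrm H_k^*(q)\\ L(\frac12,f)\ne0}}1
\end{equation}
is $\gg_{k,p}(\log q)^{-3}$. By mollification, this was raised to $\frac16(1-\frac1p)-o(1)$ in \cite{R2}, and to $\frac14(1-\frac1p)-o(1)$ by Balkanova and Frolenkov \cite{BF}. The last bound matches that of Iwaniec and Sarnak \cite{IS} for squarefree levels. The conjectured constant is $\frac12$ (Brumer \cite{Br}). At level one, a recent $2$-adic argument of Jin \cite[Theorem 1]{Jin} gives
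\begin{equation}\label{jin}
L(\half,f)\neq0\qquad(f\in \mathrm H_k^*(1),\ 4\mid k).
\end{equation}
We shall use \eqref{jin}, although the proportion one statement of Xue \cite[Theorem 1.1]{Xue} would be enough.

Here is our result.

\begin{thm}\label{main}
Let $p$ be a prime.
\begin{enumerate}
\item[(i)] There is a finite set $\cK_p$ with the following property. For every even $k\ge2$ outside $\cK_p$ there is $\nu_0(k,p)$ such that, for all $\nu\ge\nu_0(k,p)$ and all $f\in \mathrm H_k^*(p^\nu)$,
\[
L(\half,f)\ne0\iff\varepsilon_f=1 .
\]
\item[(ii)] For every even $k\ge2$ and $q=p^\nu$ with $\nu\ge3$, the set $\mathrm H_k^*(q)$ contains $O_p(k\sqrt q)$ exceptional forms, and the sum \eqref{mass} equals
\[
\half\big(1-\tfrac1p\big)+O_{k,p,\epsilon}(q^{-1/2+\epsilon}).
\]
\end{enumerate}
\end{thm}

We expect that $\cK_p$ can be taken empty, but we do not prove this. The proof gives no explicit bound for $\cK_p$ or $\nu_0$. It gives no lower bound for the central values either, so it has no consequence for Landau--Siegel zeros.

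The proof has two stages.
\begin{itemize}
\item In Section \ref{s:count} we use Kato's classes \cite{Ka} to place all exceptional forms, of all weights, in one module over the Iwasawa algebra of $\mathrm{PGL}_2(\Z_p)$. This module is torsion by \eqref{jin}, which gives the count in (ii). It follows that the exceptional forms of a given weight have bounded degree over $\Q(\mu_{p^\infty})$.
\item In Sections \ref{s:aux} to \ref{s:nonCM} we pass from this count to finiteness. Infinite sequences of exceptional forms accumulate on finitely many $p$-adic curves. Each sequence makes the Hecke eigenvalues on its curve algebraic over exponential polynomials. If one curve serves infinitely many weights, transcendence theorems bound the length of these polynomials, and this forces complex multiplication. Forms with complex multiplication are treated separately.
\end{itemize}

Several ideas are borrowed. Kato's classes were interpolated in completed homology by Nakamura \cite{Na} and by Colmez and Wang \cite{CW}. That the root number governs their position in local cohomology is the theme of \cite{BKNO}. Lemma \ref{growth} is a variant of a bound of Harris \cite{Ha}; see \cite{CE,Fu} for automorphic uses of such bounds. Deducing complex multiplication from small Hecke fields by formal rigidity is Hida's strategy for ordinary families \cite{Hi}, and Stubley \cite{St} combined it with Loxton's theorem. Section \ref{s:CM} follows Rohrlich's method \cite{Roh}.

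\smallskip
\noindent\textbf{Notation.} We fix embeddings $\Qb\subset\C$ and $\Qb\subset\Qb_p\subset\C_p$, and $v$ is the valuation with $v(p)=1$. The field generated by the $a_f(n)$ is $\Q(f)$. The letter $\ell$ denotes a prime other than $p$. Implied constants may depend on $p$, and from Section \ref{s:aux} on they may depend on $k$.

\section{Counting the exceptional forms}\label{s:count}

\subsection{Statement of the result}
Let $K=\mathrm{PGL}_2(\Z_p)$, with principal congruence subgroups $K(N)$, and let $\Lambda=\Z_p[[K]]$. The kernel $K_1$ of $\mathrm{SL}_2(\Z_p)\to\mathrm{SL}_2(\Z/p^2)$ embeds in $K$ as an open normal uniform subgroup. The ring $\Lambda_1=\Z_p[[K_1]]$ is a Noetherian domain, and a $\Lambda$-module is called \emph{torsion} if it is torsion over $\Lambda_1$.

Let $Y(N)/\Q$ be the modular curve of full level $N$. Let $H$ be the module of coinvariants of
\[
\varprojlim_n H^1\big(Y(p^n)_{\Qb},\Z_p(1)\big)=\varprojlim_n H_1\big(X(p^n)(\C),\text{cusps};\Z_p\big)
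\]
under the centre of $\mathrm{GL}_2(\Z_p)$. By Manin's theorem, $H=\Lambda\delta$, where $\delta$ is the path from $0$ to $\infty$, and $\delta$ satisfies the two-term and three-term Manin relations.

Let $\T\subset\End_\Lambda(H)$ be the closed algebra generated by the Hecke operators $T_\ell$. We use the following standard facts (see \cite{Em}). The ring $\T$ is a finite product of complete Noetherian local rings with finite residue fields. It is topologically generated by finitely many $T_\ell$. It carries a continuous two-dimensional pseudo-character of $G_\Q$ with cyclotomic determinant, sending $\mathrm{Frob}_\ell$ to $T_\ell$. A primitive form $f$ of weight $k$ and $p$-power level defines a continuous homomorphism
\[
y_f:\T\to\Zb_p,\qquad y_f(T_\ell)=\ell^{1-k/2}a_f(\ell).
\]

Let $V_k=\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$, a self-dual representation of $K$ over $\Qb_p$. Let $\pi_f$ be the local component of $f$ at $p$. For a power $N\ge p^2$ of $p$, let $\Pi_f(N)$ be the dual of $\pi_f^{K(N)}\otimes V_k$, with $\T$ acting through $y_f$.

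\begin{thm}\label{count}
There is a finitely generated torsion $\Lambda$-module $M$, with a commuting continuous action of $\T$, such that for every exceptional $f$ and every $N$ there is a $\T$- and $\Lambda$-linear map $M\to\Pi_f(N)$ whose image spans $\Pi_f(N)$. The number of exceptional forms in $\mathrm H_k^*(q)$ is $O(k\sqrt q)$.
\end{thm}

\subsection{Auxiliary lemmas}
Put $h(M,U)=\dim_{\Qb_p}\Hom_\Lambda(M,U)$.

\begin{lemma}\label{growth}
Let $M$ be a finitely generated $\Lambda$-module.
\begin{enumerate}
\item[(i)] If $M$ is torsion, then $\sum_U\dim U\cdot h(M,U)\ll_M(Nk)^2$. Here $U$ runs over the representations $\lambda\otimes V_j$ with $j\le k$ and $\lambda$ an irreducible representation of $K/K(N)$.
\item[(ii)] There is a number $\rk M\ge0$, additive in exact sequences and zero exactly when $M$ is torsion, such that for $r=0$ and for $r=2$
\[
\sum_{\substack{k\le X\\ k\equiv r\,(\mathrm{mod}\,4)}}k\,h(M,V_k)=\rk M\cdot\frac{X^3}{12}+O_M(X^2).
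\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The nilpotent matrices
$\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}1&1\\-1&-1\end{smallmatrix}\right)$
form a basis of $\mathfrak{sl}_2(\Z_p)$. So $K_1$ has an ordered basis of unipotent elements $g_1,g_2,g_3$. The graded ring of $\Lambda_1/p$ is $\F_p[X_1,X_2,X_3]$, where $X_i$ is the symbol of $g_i-1$ \cite[Theorem 7.24]{DDMS}. The elements $(g_i^N-1)^k$ kill every $U$.

Let $A$ be the image of $\Lambda_1$ in $\prod_U\End(U)$. The $U$ are irreducible and pairwise non-isomorphic, so the sum is at most the $\Z_p$-rank of $A\otimes_{\Lambda_1}M$. Now $M$ is a quotient of a finite sum of modules $\Lambda_1/\Lambda_1\alpha$ with $\alpha\ne0$, and to bound the rank we may assume $p\nmid\alpha$. If $\alpha_0$ is the symbol of $\alpha$ modulo $p$, the rank of $A/A\alpha$ is at most
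\[
\dim\F_p[X_1,X_2,X_3]/(\alpha_0,X_1^{Nk},X_2^{Nk},X_3^{Nk})\le\deg\alpha_0\cdot(Nk)^2 .
\]

(ii) Since $K$ has no non-trivial finite normal subgroup, $\Lambda$ is a prime ring \cite{AB}. Its localisation $Q$ at $\Lambda_1\smallsetminus\{0\}$ is prime and Artinian, hence simple. So $Q\otimes M^b\simeq Q^a$ for some $a\ge0$ and $b\ge1$; put $\rk M=a/b$. Clearing denominators gives maps $\Lambda^a\to M^b$ and $M^b\to\Lambda^a$ with torsion cokernels. If $M'$ is the sum of these cokernels, then $|b\,h(M,V_k)-a(k-1)|\le h(M',V_k)$. Now apply (i) to $M'$ with $N=1$.
\end{proof}

Fix a prime $c\nmid6p$. Let $\cD$ be the set of fundamental discriminants $D>0$, including $1$, with $\chi_D(p)=\chi_D(c)=1$. For $f$ of $p$-power level and $D\in\cD$, the twist $f\otimes\chi_D$ has root number $\varepsilon_f$. Let $V_f$ be the $p$-adic Galois representation of $f$, twisted to have cyclotomic determinant. We regard the dual exponential $\exp^*$ as a linear form on $H^1(\Q_p,V_f)$.

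The next lemma restates results of Kato. The passage to full level is also carried out in \cite[\S3]{Na}.

\begin{lemma}\label{kato}
There are an element $\mu\in\Lambda$ with $\Lambda/\Lambda\mu$ torsion, and continuous cocycles $z_D:G_{\Q_p}\to H$ for $D\in\cD$, with the following property. For every primitive $f$ of level $p^\nu$, $\nu\ge0$, and every $N$, there is a map
\[
\psi_f:H\to V_f\otimes\Pi_f(N),
\]
equivariant for $\Lambda$, $\T$ and $G_\Q$, whose image spans the target, and
\begin{equation}\label{recip}
\exp^*(\psi_f\circ z_D)=(\kappa_{f,D}\otimes1)\,\psi_f(\mu\delta)\qquad(D\in\cD).
\end{equation}
Here $\kappa_{f,D}$ is a linear form on $V_f$, which is zero if and only if $L(\half,f\otimes\chi_D)=0$.
\end{lemma}

\begin{proof}
All references are to \cite{Ka}, and in this proof $L$-functions have their centre at $k/2$. Let $W_k(L)$ be the first \'etale cohomology of $Y(L)_{\Qb}$ with coefficients of weight $k$. For $L\ge3$ divisible by $p$ and prime to $c$, and $1\le j\le k-1$, Kato defines modular symbols $\delta_L(k,j)\in W_k(L)$ and classes
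\[
z_L(k,r,j)={}_{c,c}z^{(p)}_{L,L}(k,r,j)\in H^1\big(\Z[1/p],W_k(L)(k-r)\big).
\]
For $k=2$ and $r=j=1$, both are compatible with traces in the tower $Y(Lp^n)$. An integral vector of $V_k$ gives a section modulo $p^n$ of the twisted coefficient sheaf on $Y(Lp^n)$. Multiplying by it and taking the trace defines the moment map
\[
\varprojlim_nH^1\big(Y(Lp^n)_{\Qb},\Z_p(1)\big)\to W_k(L)(k/2)\otimes V_k^* .
\]
By construction (\S\S4.7, 8.4), $\delta_L(k,j)$ and $z_L(k,k/2,j)$ are the moments of the weight two objects against $e_1^{j-1}e_2^{k-1-j}\det^{1-k/2}$.

Take $L=N$ and project to the $V_f$-isotypic quotient; this gives $\psi_f$. The group $K(N)$ acts trivially on $\pi_f^{K(N)}$ and irreducibly on $V_k$, and the translates of the $\delta_N(k,j)$ span $W_k(N)$ (Theorem 13.6). Hence the image of $\psi_f$ spans.

To define $z_D$, push the weight two classes along $Y(Dp^n)\to Y(p^n)\otimes\Q(\mu_D)$, take the $\chi_D$-component, and restrict to $G_{\Q_p}$, on which $\chi_D$ is trivial. The same operations send the path from $0$ to $\infty$ to $\delta$. With $\gamma=\mathrm{diag}(c,1)\in K$, put $\mu=c^2(c-\gamma)(c-\gamma^{-1})$. This divides $(c^m-\gamma^m)(c^m-\gamma^{-m})$, which is a non-zero element of $\Lambda_1$ for suitable $m$.

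It remains to prove \eqref{recip}. Let $g=f\otimes\chi_D$, $V(g)=V_g(-k/2)$ and $L=DN$. By Theorems 12.4 and 12.5, the cyclotomic Iwasawa cohomology $\mathbf H^1$ of $V(g)$ is free of rank one, and there is a linear map $x\mapsto\mathbf z_x$ from $V(g)$ to $\mathbf H^1$ with the following property. For $1\le r\le k-1$ and $\chi$ of $p$-power conductor, the dual exponential of the specialisation of $\mathbf z_x$ at $(r,\chi)$ is the form whose $\pm$-period is
\begin{equation}\label{period}
(2\pi i)^{k-r-1}L_{(p)}(g,\chi,r)\,x^\pm,\qquad\pm=(-1)^{k-r-1}\chi(-1).
\end{equation}
Extend $x\mapsto\mathbf z_x$ linearly over the cyclotomic Iwasawa algebra.

The Galois-equivariant maps $\phi:W_k(L)\to V(g)$ are spanned by those induced by correspondences; let $\phi$ be one of the latter. Pushing forward along $Y(Lp^n)\to Y(L)\otimes\Q(\mu_{p^n})$ gives a class $\mathbf z\in\mathbf H^1$ whose specialisation at $(r,1)$ is $\phi(z_L(k,r,j))$. For $r=k-1$, Theorems 4.6 and 9.5 apply to every $j$. They say that $\mathbf z$ satisfies \eqref{period} for $r=k-1$ and all $\chi$, with
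\[
x=\phi\Big(\big(c^2-c^{k+1-j}\sigma_c\,\mathrm{diag}(c,1)^*\big)\big(c^2-c^{j+1}\sigma_c\,\mathrm{diag}(1,c)^*\big)\delta_L(k,j)\Big).
\]
No Euler factor appears at the primes dividing $D$, because those of $g$ are trivial. Since $L_{(p)}(g,\chi,k-1)\ne0$ for all but finitely many $\chi$ (Theorem 13.5), we get $\mathbf z=\mathbf z_x$. This is the argument of Lemma 13.10.

Specialise at $(k/2,1)$. The operator in the last display becomes the moment of $\mu$. This gives \eqref{recip}, where $\kappa_{f,D}(x)$ is the dual exponential of $\mathbf z_x$ at $(k/2,1)$. The last assertion follows from \eqref{period}, since the Euler polynomial at $p$ does not vanish at the centre.
\end{proof}

\subsection{End of the proof of Theorem \ref{count}}
The group $G_{\Q_p}$ has finitely many topological generators, say $s$. We identify a cocycle with the tuple of its values on them. Let $B\subset H^s$ be the module of coboundaries, and put
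\[
Z_1=B+\T\Lambda z_1,\qquad Z=B+\sum_{D\in\cD}\T\Lambda z_D,
\]
\[
M_1=Z/Z_1,\qquad M_2=H/\T\Lambda\mu\delta,\qquad M=M_1\oplus M_2 .
\]
The module $M_2$ is a quotient of $\Lambda/\Lambda\mu$, so it is torsion.

We compute $\rk M_1$ at level one. Let $d_k=|\mathrm H_k^*(1)|=k/12+O(1)$. By the Manin relations, $\Hom_\Lambda(H,V_k)$ embeds in the space of period polynomials, which has dimension at most $2d_k+1$. Hence $\rk H\le\frac16$.

Let $f\in\mathrm H_k^*(1)$, and compose $\psi_f$ with the projection $\Pi_f(N)\to V_k$ given by the spherical vector. Since $V_f$ is crystalline and pure, $H^0(\Q_p,V_f)=0$, the space $H^1(\Q_p,V_f)$ has dimension $2$, and $\exp^*\neq0$. Thus the coboundaries form a subspace $B_f\subset V_f^s$ of dimension $2$, and the cocycles killed by $\exp^*$ form a subspace $F_f$ of dimension $3$. Below, homomorphisms attached to different $f$ are linearly independent, because the $y_f$ are distinct.

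Suppose $k\equiv2\pmod4$. All the $\kappa_{f,D}$ vanish by the functional equation, so $\psi_f(Z)\subset F_f\otimes V_k$. Hence $h(H^s/Z,V_k)\ge(2s-3)d_k$. By Lemma \ref{growth},
\[
\rk Z\le\frac s6-\frac{2s-3}{12}=\frac14 .
\]

Suppose $4\mid k$. Then $\kappa_{f,1}\ne0$ by \eqref{jin}. The span of $\psi_f(Z_1)$ is $Y_f\otimes V_k$ for some $Y_f\supset B_f$. If $Y_f=B_f$, then \eqref{recip} shows that the non-zero map $(\kappa_{f,1}\otimes1)\psi_f$ factors through $M_2$. Hence $h(Z_1,V_k)+h(M_2,V_k)\ge3d_k$, and $\rk Z_1\ge\frac14$. Therefore $\rk M_1=0$, and $M$ is torsion.

Now let $f$ be exceptional. By Waldspurger's theorem in the form given in \cite{BFH}, a form of root number $+1$ has a twist with non-zero central value by a real quadratic field in which finitely many prescribed primes split. So $\kappa_{f,D}\ne0$ for some $D\in\cD$, whereas $\kappa_{f,1}=0$. The map $\exp^*\circ\psi_f:Z\to\Pi_f(N)$ therefore factors through $M_1$. Let $\Pi'$ be the span of its image. By \eqref{recip}, the map $(\kappa_{f,D}\otimes1)\psi_f:H\to\Pi_f(N)/\Pi'$ factors through $M_2$, and its image spans. As $\Pi_f(N)$ is semisimple, the first assertion follows.

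Take $N=p^{\lceil\nu/2\rceil+1}$. A diagonal translate of the new vector of $\pi_f$ is fixed by $K(N)$, and its Kirillov function vanishes nowhere on $N^{-1}\Z_p^\times$. Its translates by the integral upper unipotent matrices span a space of dimension at least $\varphi(N)$. So $\dim\Pi_f(N)\gg Nk$. By the first assertion and Lemma \ref{growth}(i), the sum of $\dim\Pi_f(N)$ over the exceptional $f\in\mathrm H_k^*(q)$ is $O(N^2k^2)$. This proves the second assertion. \qed

\section{Auxiliary lemmas}\label{s:aux}

\subsection{Position of the exceptional forms}
By Shimura \cite{Sh}, the Galois conjugates of an exceptional form are exceptional.

\begin{lemma}\label{degree}
Let $f\in\mathrm H_k^*(q)$ be exceptional. Then $[\Q(f):\Q]\ll\sqrt q$, and $\Q(f)$ contains a subfield of $\Q(\mu_{p^\infty})$ of degree $\gg\sqrt q$. In particular, $f$ has $O(1)$ conjugates over $\Q(\mu_{p^\infty})$ and $\gg\sqrt q$ conjugates over $\Q_p$.
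\end{lemma}

\begin{proof}
The first bound follows from Theorem \ref{count}. The second is well known (cf.\ \cite{Br}). For large $\nu$, the Weil parameter of $\pi_f$ is $\theta\oplus\theta^{-1}$ or is induced from $\theta$, where $\theta$ is a character of $E^\times$ with $[E:\Q_p]\le2$. The conductor exponent of $\theta$ is $e\nu/2+O(1)$, where $e$ is the ramification index of $E$. So $\theta$ has order $\gg\sqrt q$ on $1+p^2\mathcal O_E$. Some element of inertia therefore has trace $\zeta+\zeta^{-1}$ with $\zeta\in\mu_{p^\infty}$ of order $\gg\sqrt q$, and this trace lies in $\Q(f)$.
\end{proof}

Let $a_1,\dots,a_m$ generate the Jacobson radical $\fm$ of $\T$.

\begin{lemma}\label{boundary}
Given $k$ and $\epsilon>0$, only finitely many exceptional $f$ of weight $k$ satisfy $v(y_f(a_i))\ge\epsilon$ for all $i$.
\end{lemma}

\begin{proof}
Let $f$ be such a form, with $n$ conjugates over $\Q$, of which $n'$ are conjugate to $f$ over $\Q_p$. The conjugates are linearly independent. By the valence formula there are $m_1,\dots,m_n\ll q$ with $\Delta=\det(a_{f^\sigma}(m_j))\ne0$. The $m_j$ are prime to $p$, since $a_f(p)=0$. The integer $\Delta^2$ has size $q^{O(n)}$, so $v(\Delta)\ll\sqrt q\log q$.

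Each column of the matrix has the form $(y_{f^\sigma}(b))_\sigma$ with $b\in\T$. The group $\T/\fm^h$ has $O(h^m)$ generators; choose $h\gg(n')^{1/m}$ such that $n'/2$ generators suffice. Consider a minor of order $n'$ taken from the $n'$ rows above. Write each $b$ as a combination of the generators plus an element of $\fm^h$, and expand. Every non-zero term has at least $n'/2$ columns from $\fm^h$, so the minor has valuation at least $\epsilon hn'/2$. Laplace expansion gives $v(\Delta)\gg\epsilon(\sqrt q)^{1+1/m}$. Hence $q$ is bounded.
\end{proof}

\begin{lemma}\label{curve}
Let $a\in\fm$. There are $e\ge1$ and a quotient $B$ of $\T[[u]]/(a^eu-p)$, finite over $\Z_p[[a,u]]$, with the following property. For all but finitely many exceptional $f$, of any weight, with $v(y_f(a))<1/e$, the map $y_f$ extends continuously to $B$.
\end{lemma}

\begin{proof}
Let $M$ be the module of Theorem \ref{count}, divided by its $p$-power torsion. Its generators are killed by elements of $\Lambda_1\smallsetminus p\Lambda_1$. So $M/pM$ has dimension at most $2$, where dimension means the Krull dimension of the graded module.

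Let $M_0\subset M$ be the preimage of the $a$-power torsion of $M/pM$, and choose $e\geq1$ with $a^eM_0\subset pM$. Since $a$ is injective on $M/M_0$, additivity of multiplicities shows that $M/(M_0+aM)$ has dimension at most $1$. Lift a homogeneous parameter of its graded module to an element $x$ of the maximal ideal of $\Lambda_1$. Then $M/(M_0+aM+xM)$ is finite.

Let $M'$ be $M[[u]]/(a^eu-p)$ divided by its $a$-power torsion. It is a compact module over the commutative ring $\T[[u,x]]$. The image of $M_0$ lies in $uM'$, so $M'/(a,u,x)M'$ is finite. Hence $M'$ is finite over $\Z_p[[a,u,x]]$, and so is $\T[[u,x]]/I$, where $I$ is the annihilator of $M'$. Let $J\subset\T[[u]]$ be generated by the coefficients in $x$ of the elements of $I$. Then $B=\T[[u]]/J$ is finite over $\Z_p[[a,u]]$.

Let $y:\T\to\Qb_p$ be a continuous homomorphism with $v(y(a))<1/e$, extended by $u\mapsto p/y(a)^e$. The fibres of $M$ and $M'$ at $y$ coincide; call them $M_y$. Suppose that $M_y\ne0$ and $y(J)\ne0$. Then $M_y$ is killed by a non-zero power series in $x$, so it is finite-dimensional. It has an irreducible quotient $U$ as a representation of $K_1$, and $y$ occurs in the finite-dimensional space $\Hom_{\Lambda_1}(M,U)$. Every such $U$ is the tensor product of a smooth and an algebraic representation, so there are only countably many such $y$.

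It follows that the complement of the zero set of $J$ in $\mathrm{Spec}\,(\T[[u,x]]/I)[1/p]$ has countably many $\Qb_p$-points. A Zariski open set of positive dimension would have uncountably many, by Cohen's structure theorem. So this complement is finite, and there are only finitely many such $y$. Finally, $M_{y_f}\ne0$ for exceptional $f$, and $y_f$ determines $V_f$, hence $f$.
\end{proof}

\subsection{Two transcendence lemmas}

\begin{lemma}\label{ax}
Let $F$ be a field with a set $\Delta$ of derivations, whose field of constants $C$ contains $\Q_p$. Let $s\mapsto t^s$ be a homomorphism $\Z_p^r\to F^\times$. Assume that $s\mapsto(\partial t^s/t^s)_{\partial\in\Delta}$ is $\Z_p$-linear, and that its image spans an $F$-space of dimension $r-1$. If
\[
\trdeg_CC(t^{s_1},\dots,t^{s_n})\le n-2
\]
for some $\Q$-linearly independent $s_1,\dots,s_n$, then $t^s\in C$ for some $s\ne0$.
\end{lemma}

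\begin{proof}
Lengthening the list, we may assume that the $s_i$ span $\Q_p^r$. Adjoin indeterminates $x_1,\dots,x_r$, and extend the derivations so that $\partial\langle s,x\rangle=\partial t^s/t^s$. Let $C'$ be the new field of constants. Ax's theorem \cite[Theorem 3]{Ax} states that if $\partial y_i=\partial z_i/z_i$ for $1\le i\le n$, and no non-trivial monomial in the $z_i$ is constant, then $\trdeg_{C'}C'(y,z)\ge n+\mathrm{rank}(\partial y_i)$. Take $y_i=\langle s_i,x\rangle$ and $z_i=t^{s_i}$. If the lemma were false, we would get $r+n-2\ge n+r-1$.
\end{proof}

The next lemma is a weak form of the expectation that cusp forms are never ``magnetic'' \cite{PZ}.

\begin{lemma}\label{magnetic}
Let $f$ be a primitive form of weight $k\ge8$. There are infinitely many $\ell$ for which $a_f(\ell)/\ell^3$ is not an algebraic integer.
\end{lemma}

\begin{proof}
Suppose not. Remove from $f$ the coefficients whose index is divisible by one of finitely many primes, and take the trace to $\Q$. By the Hecke relations, we obtain a cusp form $g=\sum b(n)e(nz)\ne0$ on some $\Gamma=\Gamma_0(Q)$ with $b(n)\in n^3\Z$. Put $F_i=\sum b(n)n^{-i}e(nz)$ for $i=1,2$.

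We claim that $E_2,E_4,E_6,F_1,F_2$ are algebraically independent. Let $\mathscr F$ be the differential field generated by $z$, $E_2$ and the modular forms on $\Gamma$. For a polynomial $P$ of degree at most $k-2$, put $I_P(z)=\int_z^{i\infty}g(w)P(w)\,dw$. Suppose that $F_1,F_2$ are algebraically dependent over $\mathscr F$. Then so are $I_1$ and $I_w$, and Ostrowski's theorem on primitives \cite{Os} gives $I_P\in\mathscr F$ for some $P\ne0$. These $P$ form a $\Gamma$-stable subspace, so all the $I_P$ lie in $\mathscr F$.

For $\phi\in\mathscr F$, the function $\phi(\gamma z)$ is rational in the entries of $\gamma\in\Gamma$. So the period cocycle of $g$ extends to a rational, hence regular, cocycle on $\mathrm{SL}_2$. It is then a coboundary, contrary to the Eichler--Shimura theorem. As $E_2,E_4,E_6$ are independent, the claim follows.

Give the five series the weights $2,4,6,k-2,k-4$. For large even $w$, there are $\asymp w^4$ monomials of weight $w$ in them. Their $n$th coefficients are integers of size $(n+2)^{O(w)}$. Siegel's lemma gives an integral combination $\Phi\neq0$ of these monomials whose order at infinity is $n\gg w^4$ and whose leading coefficient $\beta$ has size $n^{O(w)}$.

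Let $\ell\nmid6Q$ and $\theta=\frac1{2\pi i}\frac d{dz}$. Modulo $\ell$ we have $E_2\equiv E_{\ell+1}$, $E_{\ell-1}\equiv1$ and $F_i\equiv\theta^{\ell-1-i}g$, and $\theta$ raises the weight of a modular form by $\ell+1$. So $\Phi$ is congruent to a modular form on $\Gamma$ of weight $O(w\ell^2)$. By Sturm's bound, $\Phi\equiv0\pmod\ell$ whenever $\ell$ is less than a small multiple of $\sqrt{n/w}$. All these primes divide $\beta$, so $\sqrt{n/w}\ll w\log n$. This contradicts $n\gg w^4$ for large $w$.
\end{proof}

\section{Forms with complex multiplication}\label{s:CM}

In this section we prove the following result.

\begin{proposition}\label{CM}
For each $k$, only finitely many exceptional forms of weight $k$ have complex multiplication.
\end{proposition}

\begin{proof}
Let $f=\sum_\fa\Psi(\fa)e(z\,\mathrm N\fa)$ be such a form, of large level $q$. Its imaginary quadratic field $E$ is ramified only at $p$, so we may fix $E$. Let $h$ be its class number and $\mathfrak p$ its prime above $p$. We have $\Psi((\alpha))=\alpha^{k-1}\eta(\alpha)$, where $\eta$ is a character of $\mathcal O_{\mathfrak p}^\times$ of conductor $\mathfrak p^{\nu+O(1)}$ which equals $\chi_E$ on $\Z_p^\times$.

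There is a number field $F\supset E(\mu_{2p})$, independent of $f$, such that $\Psi$ takes its values in $F^\times\mu_{p^\infty}$. Call an ideal $\fa$ prime to $p$ \emph{good} if $\Psi(\fa)\in F$. The mean of the conjugates of $\Psi(\fa)$ over $F$ is zero unless $\fa$ is good. All conjugates of $f$ are exceptional, so the approximate functional equation gives
\begin{equation}\label{afe}
0=\sum_{\fa\ \mathrm{good}}\frac{\Psi(\fa)}{\mathrm N\fa^{k/2}}\,W\Big(\frac{\mathrm N\fa}{\sqrt q}\Big),\qquad W(y)=\frac{\Gamma(k/2,2\pi y)}{\Gamma(k/2)} .
\end{equation}
The ideals $(n)$ contribute $\sum\chi_E(n)n^{-1}W(n^2/\sqrt q)=L(1,\chi_E)+o(1)$. Every other good ideal is $n\fa$, with $\fa\ne(1)$ good and primitive.

We have $\eta(\beta)^2=\eta(\beta/\bar\beta)$, so $\eta$ has order $\gg\sqrt q$ on the local units of norm one. These form a group $\mu_E\times\Z_p$, where $\mu_E$ is the group of roots of unity of $E$. Hence there is a power $P\gg\sqrt q$ of $p$ such that
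\begin{equation}\label{cong}
(\beta)\text{ good}\ \Longrightarrow\ \beta\equiv\xi\bar\beta\pmod P\ \text{ for some }\xi\in\mu_E .
\end{equation}
Let $\fa\ne(1)$ be good and primitive, and write $\fa^h=(\alpha)$. Since $\fa\ne\bar\fa$, \eqref{cong} gives $|\alpha|\ge P/2$. So $\mathrm N\fa\gg q^{1/h}$.

Next fix a good ideal $\fa'$. If $\fa$ is good, primitive, in the class of $\fa'$ and of norm at most $X$, then $\fa\bar\fa'=(\beta)$ is good. Here $\beta$ is a primitive vector of $\bar\fa'$ with $|\beta|^2\le X\,\mathrm N\fa'$. By \eqref{cong}, it lies in one of $O(1)$ sublattices of covolume $\gg P\,\mathrm N\fa'$. A disc centred at $0$ contains $O(1+\text{area}/\text{covolume})$ primitive vectors of a plane lattice. So there are $O(1+X/\sqrt q)$ good primitive ideals of norm at most $X$.

The remaining terms of \eqref{afe} therefore contribute $O(q^\epsilon(q^{-1/(2h)}+q^{-1/4}))$. Since $L(1,\chi_E)>0$, the level $q$ is bounded.
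\end{proof}

\section{Forms without complex multiplication}\label{s:nonCM}

Our goal is now the following result.

\begin{proposition}\label{nonCM}
Only finitely many weights $k$ carry infinitely many exceptional forms without complex multiplication.
\end{proposition}

\subsection{Beginning of the proof of Proposition \ref{nonCM}}
Suppose that for each $k$ in an infinite set $\cK$ there is a sequence $(f_{k,n})_n$ of distinct such forms. We shrink $\cK$ and pass to subsequences freely. By Lemma \ref{boundary}, we may assume that there is one $a\in\fm$ with $v(y_{f_{k,n}}(a))\to0$ for every $k\in\cK$. By Lemma \ref{degree}, we may assume that the number $d=d(k)$ of conjugates of $f_{k,n}$ over $\Q(\mu_{p^\infty})$ does not depend on $n$.

Fix a non-principal ultrafilter on the integers $n$; ``almost all'' and ``limit'' refer to it. Let $\bC$ be the ring of bounded sequences in $\C_p$ modulo those with limit $0$. It is a complete, algebraically closed valued field. Put $\varphi_k=\lim_n y_{f_{k,n}}:\T\to\bC$.

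Let $\cE$ be the completion of $\Frac\Z_p[[a]]$ for the Gauss norm. By Weierstrass preparation, $\varphi_k$ induces an isometric embedding of $\cE$ in $\bC$. By Lemma \ref{curve}, $\varphi_k$ factors through $B\otimes_{\Z_p[[a,u]]}\cE$, where $u\mapsto p/a^e$. This is a finite $\cE$-algebra, so it has finitely many maximal ideals. After shrinking $\cK$, we therefore have a finite extension $\cE'$ of $\cE$ and a single homomorphism
\[
\varphi:\T\to\cE',\qquad b_\ell:=\varphi(T_\ell),
\]
such that $\varphi(\T)$ generates $\cE'$ over $\cE$ and each $\varphi_k$ is $\varphi$ followed by an isometric embedding $\cE'\to\bC$. When $k$ is fixed, we regard $\cE'$ as a subfield of $\bC$.

\begin{lemma}\label{torus}
Let $k\in\cK$. There are a ring $\mathcal O=\Z_p[\mu_{p^m}]$ and a subgroup $A\simeq\Z_p^r$ of $\bC^\times$ with the following properties.
\begin{enumerate}
\item[(i)] The ring $\mathcal O[[A]]$ embeds in $\bC$, isometrically for the Gauss norm. The ring $R$ generated by $\mathcal O[[A]]$ and $\varphi(\T)$ is finite over $\mathcal O[[A]]$.
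\item[(ii)] For almost all $n$, the map $y_{f_{k,n}}$ is $\varphi$ followed by a homomorphism $R\to\Zb_p$ which sends $A$ to roots of unity.
\item[(iii)] Each $b_\ell$ is a root of a monic $P_\ell\in\Q(\mu_{p^m})[A][Y]$ of degree $d$. The roots of $P_\ell$, multiplied by $\ell^{k/2-1}$, are integral over $\Z[A]$. If $P_\ell$ is specialised by any complex embedding of $\Q(\mu_{p^m})$ and any unitary character of the abstract group $A$, all its roots lie in $[-2\sqrt\ell,2\sqrt\ell]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu^*\subset\bC^\times$ be the group of limits of sequences in $\mu_{p^\infty}$. Since $\mu_{p^\infty}$ is uniformly discrete, two such sequences with the same limit agree for almost all $n$. Thus $\mu^*$ is a divisible $\Z_p$-module with torsion $\mu_{p^\infty}$. Choose a complement $\mathbf A$ to the torsion. For a finitely generated submodule $A\subset\mathbf A$, representatives of a basis give characters $\xi_n:A\to\mu_{p^\infty}$, and the order of $\xi_n(t)$ has limit $\infty$ for each $t\ne1$ in $A$.

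We show that the limit map $\mathcal O[[A]]\to\bC$ is isometric, for any $m$. Let $\mathfrak q$ be the kernel of the induced map from $\overline\F_p[[A]]$ to the residue field of $\bC$. The inertia group of $\Q_p$ acts isometrically, so the prime $\mathfrak q$ is stable under the action of $\Z_p^\times$ on $A$. By Chai's theorem \cite{Ch}, an integral closed formal subscheme of a formal torus over $\overline\F_p$ which is stable under $\Z_p^\times$ is a formal subtorus. So if $\mathfrak q\ne0$, then $t-1\in\mathfrak q$ for some $t\ne1$. This is impossible, since $v(\xi_n(t)-1)$ has limit $0$.

An element of $\Z[\mu_{p^\infty}]$ whose conjugates are bounded by $X$ is a sum of $O(X^2)$ terms $\pm\zeta$ with $\zeta\in\mu_{p^\infty}$. This is the easy case of Loxton's theorem \cite{Lo}: for the mean square of the conjugates, $\Z[\mu_{p^j}]$ is an orthogonal sum of copies $\zeta\Z[\mu_p]$ of one lattice. Apply this to the coefficients of $\prod_f(Y-a_f(\ell))$, where $f$ runs over the $d$ conjugates of $f_{k,n}$ over $\Q(\mu_{p^\infty})$. They are bounded in terms of $k$ and $\ell$, by Deligne's bound. After rescaling, we obtain a polynomial $P_\ell$ over $\Z[\mu_{p^\infty}][1/\ell][\mathbf A]$ which specialises to $\prod_f(Y-y_f(T_\ell))$ for almost all $n$. It has the root $b_\ell$ and the integrality property in (iii).

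We need one $A$ and one $\mathcal O$ for all $\ell$. Let $\mathscr P\subset\T^{\widehat\otimes d}$ be the closed algebra generated by the coefficients of all the $\prod_{i\le d}(Y-T_\ell^{(i)})$. The coefficients for finitely many $\ell$ generate a closed Noetherian subalgebra over which $\T^{\widehat\otimes d}$ is finite. Hence finitely many $\ell$ suffice to generate $\mathscr P$ topologically. Choose $A$ and $\mathcal O$ so that $P_\ell\in\mathcal O[A][Y]$ for these $\ell$. The $d$ conjugates define a limit map $\T^{\widehat\otimes d}\widehat\otimes\,\mathcal O[[A]]\to\bC$. Its image is a complete Noetherian local ring in which $\mathcal O[[A]]$ is closed, so $\mathscr P$ maps into $\mathcal O[[A]]$. By the injectivity proved above, applied to larger $A$ and $\mathcal O$, every $P_\ell$ lies in $\mathcal O[A][Y]$. In particular, $R$ is the image of $\T\widehat\otimes\,\mathcal O[[A]]$ and is finite over $\mathcal O[[A]]$. This proves (i).

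Let $\mathfrak P$ be the kernel of $\T\widehat\otimes\,\mathcal O[[A]]\to R$. Let $\mathfrak P_0\subset\mathfrak P$ be the prime ideal of elements that vanish at $(y_{f_{k,n}},\xi_n)$ for almost all $n$. The quotient by $\mathfrak P_0$ is also finite over $\mathcal O[[A]]$, and $\mathfrak P\cap\mathcal O[[A]]=0$. So $\mathfrak P=\mathfrak P_0$. As this ideal is finitely generated, (ii) follows.

Finally, fix a complex embedding of $\Q(\mu_{p^m})$. By Weyl's criterion, the conjugates of $\xi_n$ over $\Q(\mu_{p^m})$ equidistribute in the dual of any finitely generated subgroup of $A$. At these characters the roots of $P_\ell$ lie in $[-2\sqrt\ell,2\sqrt\ell]$. By continuity the same holds at all characters.
\end{proof}

Fix $k_0\in\cK$.

\subsection{The transcendence degree is infinite}\label{ss:trdeg}
We show that the $b_\ell$ generate a field of infinite transcendence degree over $\Q$. We use twice the following remark: an element which is algebraic over a normal domain $S$, and integral over a polynomial or Laurent polynomial ring over $S$, is integral over $S$.

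Suppose that a finite tuple $\mathbf b$ of the $b_\ell$ is a transcendence basis. Apply Lemma \ref{torus} to $k_0$. All the $b_\ell$ are algebraic over $\Z[A_1]$ for some finitely generated subgroup $A_1\subset A$. By (iii) and the remark, every $\ell^{k_0/2-1}b_\ell$ is integral over $\Z[A_1]$. By Noether normalisation, there is $\Theta\ne0$ in $\Z[\mathbf b]$ such that $\Z[A_1][\mathbf b,1/\Theta]$ is integral over a polynomial ring over $\Z[\mathbf b,1/\Theta]$. So every $\ell^{k_0/2-1}b_\ell$ is integral over $\Z[\mathbf b,1/\Theta]$.

Take $k\ge k_0+6$ in $\cK$. By (ii), there is $f=f_{k,n}$ such that $y_f$ factors through $\varphi(\T)$ and does not kill $\Theta$. Then the numbers $\ell^{(k_0-k)/2}a_f(\ell)$ are integral over one finitely generated subring of $\Qb$. This contradicts Lemma \ref{magnetic}.

\subsection{Comparison of two weights}
Let $k\in\cK$. We first show that Lemma \ref{torus} holds with $r=1$.

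Let $t_1,\dots,t_r$ be a basis of $A$, and let $\mathscr L$ be the closure of $\Frac R$ in $\bC$. It contains $\cE'$, and it is finite over the completion of $\Frac\mathcal O[[A]]$. The derivations $\partial_i=t_i\,\partial/\partial t_i$ extend continuously to $\mathscr L$. A non-zero multiple of $\partial_i$ preserves $R$, and is therefore continuous for the adic topology of $R$. Hence $\partial_i=(\partial_ia)\,d/da$ on $\Z_p[[a]]$, and so on $\cE'$. The $\partial_ia$ are not all zero, since $a$ is transcendental over $\Q_p$.

Let $\Delta$ be the space of $\mathscr L$-combinations of the $\partial_i$ that kill $a$. It has dimension $r-1$, and it kills every $b_\ell$. Two algebraically independent $b_\ell$ are algebraic over the field generated by finitely many multiplicatively independent elements of $A$. So Lemma \ref{ax} applies, and after a change of basis $\Delta$ kills $t_1$. Then $\Delta$ is spanned by $\partial_2,\dots,\partial_r$.

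Monomials in $t_2,\dots,t_r$ with distinct exponents in $\Z_p^{r-1}$ are linearly independent over the constants of $\Delta$. So $P_\ell(b_\ell)=0$ remains true when we put $t_2=\dots=t_r=1$. Properties (i)--(iii) now hold with $A=t_1^{\Z_p}$. We adopt this choice, and write $t_k$, $A_k$, $R_k$, $\mathscr L_k$, $P_{k,\ell}$ for the resulting objects.

The field $\mathscr L_k$ is complete and discretely valued. Its residue field is a local field of characteristic $p$ in which $a$ is non-zero and topologically nilpotent. So $\mathscr L_k$ is finite over $\cE'$. Embed all the $\mathscr L_k$ in one algebraic closure $\overline\cE$ of $\cE'$. The derivation $d/da$ extends uniquely to $\overline\cE$, and its field of constants is an algebraic closure of $\Q_p$, which we identify with $\Qb_p$. Extend $s\mapsto t_k^s$ to a homomorphism $\Q_p\to\overline\cE^\times$, and put $t=t_{k_0}$.

Apply Lemma \ref{ax} to $(s,s')\mapsto t^st_k^{s'}$ and $\Delta=\{d/da\}$. Its hypothesis holds because two algebraically independent $b_\ell$ are algebraic both over $\Q(A_{k_0})$ and over $\Q(A_k)$. Thus $dt_k/t_k\in\Q_p^\times\,dt/t$. Rescale the exponent in $s\mapsto t_k^s$ so that $dt_k^s/t_k^s=s\,dt/t$. Then
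\[
t^s=\chi_k(s)\,t_k^s
\]
for a homomorphism $\chi_k:\Q_p\to\Qb_p^\times$. On a small compact open subgroup, $\chi_k$ takes values in the units of a finite extension of $\Q_p$. It is continuous there, because subgroups of finite index in $\Z_p$ are open. Hence there is $\beta_k\in\Qb_p$ with
\begin{equation}\label{exp}
\chi_k(s)=\exp(\beta_ks)\qquad(s\text{ small}).
\end{equation}

\subsection{Bounding the number of exponents}\label{ss:length}
The $t^s$, $s\in\Q_p$, are linearly independent over $\Qb_p$, since they have distinct logarithmic derivatives. Their span is a normal domain, and it is also the span of the $t_k^s$. Write the minimal polynomial of $b_\ell$ over its fraction field as
\[
Q_\ell(Y)=Y^{d_\ell}+\sum_{i=1}^{d_\ell}\sum_{s}c_{i,s}\,t^s\,Y^{d_\ell-i},
\]
and let $S_\ell$ be the finite set of $s$ for which some $c_{i,s}\ne0$. In the basis $t_k^s$, the coefficients are $c_{i,s}\chi_k(s)$. Since $Q_\ell$ is an irreducible factor of $P_{k,\ell}$, we have $d_\ell\le d(k_0)$, and Lemma \ref{torus}(iii) gives three facts.
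\begin{enumerate}
\item[(a)] The $c_{i,s}\chi_k(s)$ generate a number field whose degree is bounded in terms of $k$ alone. Indeed, automorphisms over $\Q(\mu_{p^m})$ permute the irreducible factors of $P_{k,\ell}$.
\item[(b)] The numbers $\ell^{i(k/2-1)}c_{i,s}\chi_k(s)$ are algebraic integers.
\item[(c)] All conjugates of $c_{i,s}\chi_k(s)$ have modulus at most $(4\sqrt\ell)^{d_\ell}$, and $S_\ell=-S_\ell$. Indeed, they are Fourier coefficients of real trigonometric polynomials with this bound.
\end{enumerate}

By \S\ref{ss:trdeg}, the union of the $S_\ell$ contains three $\Q$-linearly independent elements. By (a), every $\chi_k$ is algebraic at them. The $p$-adic six exponentials theorem \cite{Se} states that if $\beta,\beta'$ are $\Q$-linearly independent, and so are $s_1,s_2,s_3$, and the six numbers $\exp(\beta s_i)$, $\exp(\beta's_i)$ are defined, then one of them is transcendental. By \eqref{exp}, the $\beta_k$ therefore lie on one $\Q$-line. Choose $k_1\in\cK$ and $j_k\in\Q$ with $\beta_k=j_k\beta_{k_1}$, taking $j_k=0$ if all the $\beta_k$ vanish. With $\chi=\chi_{k_1}$ we have
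\begin{equation}\label{power}
\chi_k(s)=\chi(s)^{j_k}\quad\text{up to roots of unity}.
\end{equation}

Let $w$ be a valuation of $\Qb$ with $w(\ell)=1$. By (a), (b) and (c) for $k_0$ and $k_1$, and by taking norms, there is $C$ independent of $\ell$ and $w$ such that
\begin{equation}\label{val}
|w(c_{i,s})|\le C\quad\text{and}\quad|w(\chi(s))|\le C\qquad\text{whenever }c_{i,s}\ne0 .
\end{equation}

Suppose that $j_k$ is bounded on an infinite subset of $\cK$. By (b), \eqref{power} and \eqref{val}, there is an integer $C'$ such that $\ell^{C'}b_\ell$ is integral over $\Z[A_k]$, for all $\ell$ and all $k$ in this subset. By Lemma \ref{torus}(ii), some $f=f_{k,n}$ has $a_f(\ell)$ divisible by $\ell^{k/2-1-C'}$ for all $\ell$. For large $k$ this contradicts Lemma \ref{magnetic}.

Hence $|j_k|\to\infty$, and $\beta_{k_1}\ne0$. Fix $\ell$, an exponent $s\in S_\ell$, and a place of $\Qb$, finite or infinite, not above $\ell$. By (b) and (c), both $|\chi_k(s)|$ and $|\chi_k(-s)|$ are bounded at this place independently of $k$. By \eqref{power}, $|\chi(s)|=1$ there.

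The numbers $\chi(s)$, $s\in S_\ell$, lie in a number field of degree bounded independently of $\ell$. By \eqref{val}, they generate boundedly many different fractional ideals. If $\chi(s)$ and $\chi(s')$ generate the same ideal, then $\chi(s-s')$ is a root of unity by Kronecker's theorem, and $s=s'$ by \eqref{exp}. So $|S_\ell|$ is bounded. We have shown that \emph{there is $J$ such that every $Q_\ell$ has at most $J$ non-zero coefficients $c_{i,s}$.}

\subsection{End of the proof of Proposition \ref{nonCM}}
Let $\partial=t\,d/dt$, $F=\overline\cE$ and $n=2J+2$. Each $b_\ell$ is a simple root of a polynomial $Y^{d_\ell}+\sum_{j\le J}w_jY^{e_j}$ with $\partial w_j=s_jw_j$ and $\partial s_j=0$. So $\partial^ib_\ell$ is a rational function of $b_\ell$, the $w_j$ and the $s_j$, and this function depends only on $i$, $d_\ell$ and the $e_j$. The jets $(\partial^ib_\ell)_{0\le i<n}$ therefore lie in one closed subvariety $\mathscr V\subset F^n$ of dimension at most $2J+1<n$.

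Let $\tau:G_\Q\to R_{k_0}$ be the pseudo-character. It is continuous, and a multiple of $\partial$ is a continuous derivation of $R_{k_0}$. By Chebotarev's theorem, the jet of $\tau(g)$ lies in $\mathscr V$ for every $g\in G_\Q$.

Let $\rho:G_\Q\to\mathrm{GL}_2(F)$ have trace $\tau$ and cyclotomic determinant. The Zariski closure of its image contains $\mathrm{SL}_2$. Otherwise $\tau$ would equal $2$ on all commutators of an open subgroup. By Lemma \ref{torus}(ii), the same would hold for one of the forms $f_{k_0,\bullet}$, and Ribet's theorem \cite{Ri} excludes this for a form without complex multiplication.

Put $D=F[\epsilon]/(\epsilon^n)$, and let $\rho_D=\sum_{i<n}\partial^i\rho\,\epsilon^i/i!$, a representation in $\mathrm{GL}_2(D)$. Let $\mathscr G$ be the Zariski closure over $F$ of its image, and $\mathfrak g$ the Lie algebra of $\mathscr G$. The determinant of $\rho$ is killed by $\partial$, so $\mathfrak g\subset F\oplus\mathfrak{sl}_2(D)$. By the Levi--Malcev theorem, we may conjugate so that $\mathfrak g\supset\mathfrak{sl}_2(F)$. Decomposing $\mathfrak g$ under $\mathfrak{sl}_2(F)$ gives
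\[
\mathfrak g=(\mathfrak g\cap F)\oplus\mathfrak{sl}_2(D')
\]
for a subspace $D'\subset D$, and taking brackets shows that $D'$ is a subalgebra. The identity component of $\mathscr G$ then has traces in $D'$.

Some $\tau(g)$ is non-constant, because $\partial a\ne0$ and the $b_\ell$ generate $\varphi(\T)$ topologically. Then $\partial\tau(g^m)\ne0$ for every $m\ge1$. For suitable $m$, the trace of $\rho_D(g^m)$ is thus an element of $D'$ with non-zero coefficient of $\epsilon$. Such an element generates $D$. So $D'=D$ and $\mathscr G\supset\mathrm{SL}_2(D)$. Every element of $D$ is then a trace on $\mathscr G$, which forces $\mathscr V=F^n$. This contradiction proves Proposition \ref{nonCM}. \qed

\section{Proof of Theorem \ref{main}}

Let $\cK_p$ be the finite set of weights in Proposition \ref{nonCM}. For $k\notin\cK_p$, Propositions \ref{CM} and \ref{nonCM} leave only finitely many exceptional forms of weight $k$. This is (i).

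The count in (ii) is Theorem \ref{count}. The harmonic weights are $O(q^{-1+\epsilon})$ by \cite{HL}, so \eqref{mass} equals
\[
\frac12\sumh_{f\in\mathrm H_k^*(q)}1+\frac12\sumh_{f\in\mathrm H_k^*(q)}\varepsilon_f+O(q^{-1/2+\epsilon}).
\]
The first sum is $1-1/p+O(1/q)$ by \cite[Corollaire 3]{R1}. For the second, apply the Petersson formula to the first Fourier coefficients at the cusps $\infty$ and $0$, in the orthogonal basis of \cite[Lemme 8]{R1}. For $\nu\ge3$, no old vector of that basis has a non-zero first coefficient at both cusps. So the spectral side is $\pm\sum^{\mathrm h}\varepsilon_f$. The geometric side has no diagonal term, and its moduli are $c\sqrt q$ with $p\nmid c$. By Weil's bound it is
\[
\ll\sum_{c\ge1}c^{1/2+\epsilon}(c\sqrt q)^{-k}\ll q^{-1}.
\]
This proves (ii). \qed

\end{document}
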